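\documentclass{amsart}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{prop}{Proposition}

\numberwithin{equation}{section}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\mov}{\operatorname{mov}}

\begin{document}

\title[Unlabelled planar graphs]{Asymptotic enumeration and limit laws of
unlabelled planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the number of planar graphs on $n$ vertices, counted up to
isomorphism, is asymptotic to $u\cdot n^{-7/2}\gamma_u^n$, where $u>0$ and
$27.44<\gamma_u<27.5$. This estimate and that of Gim\'enez and Noy for
labelled graphs are the two extreme cases of a single theorem. We also show
that the number of edges of a random unlabelled planar graph is
asymptotically normal, and we count unlabelled planar graphs with $n$
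vertices and $\lfloor qn\rfloor$ edges for every $q\in(0,3)$. Here there is
a phase transition at a density strictly between $1$ and $3$. The main new
ingredient is a comparison between doubly rooted 2-connected graphs and
doubly rooted planar maps.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

The purpose of this paper is to determine the asymptotic number of planar
graphs up to isomorphism, counted by vertices, by edges, and by both. Graphs
are simple; maps may have multiple edges.

Let $g_n$ and $u_n$ be the numbers of labelled and of unlabelled planar
graphs on $n$ vertices. Building on work of Bender, Gao and
Wormald~\cite{BGW}, Gim\'enez and Noy~\cite{GN} proved that
\begin{equation}\label{eq:GN}
 g_n\sim g\cdot n^{-7/2}\gamma^n n!,\qquad \gamma\approx 27.22688.
\end{equation}
They left the unlabelled problem open. It is a much older question, surveyed
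in~\cite{LW}. The limit $\gamma_u=\lim u_n^{1/n}$ exists~\cite{DVW}, and it
satisfies
$$
 \gamma<\gamma_u<30.061.
$$
The first inequality, due to McDiarmid, Steger and Welsh~\cite{MSW}, holds
because most planar graphs have exponentially many automorphisms. The second
comes from an encoding by Bonichon et al.~\cite{BGHPS}.

Precise unlabelled estimates are known for outerplanar graphs~\cite{BFKV}
and for other subcritical classes~\cite{DFKKR}. The work closest to ours is
that of Stufler~\cite{Stufler}, who recently obtained one for \emph{cubic}
planar graphs, using computer-assisted bounds and local large deviation
theorems. He announces there a solution of the general problem in
subsequent work; we are not aware that it has appeared.

\begin{theorem}\label{th:main}
The number of unlabelled planar graphs on $n$ vertices satisfies
$$
 u_n\sim u\cdot n^{-7/2}\gamma_u^n,
$$
where $u$ is a positive constant and $27.44<\gamma_u<27.5$.
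\end{theorem}

In particular, an optimal encoding of planar graphs uses
$\log_2\gamma_u\approx4.78$ bits per vertex. The estimate belongs to a
family that also contains~(\ref{eq:GN}). Let $\mov(\sigma)$ be the number of
points moved by a permutation $\sigma$, and set
$$
 g_n(\theta)=\frac1{n!}\sum_\Gamma\ \sum_{\sigma\in\Aut(\Gamma)}
 \theta^{\mov(\sigma)},
$$
where $\Gamma$ runs over the labelled planar graphs on $n$ vertices. Define
$c_n(\theta)$ in the same way for connected graphs. Then $g_n(0)=g_n/n!$
and, by Burnside's lemma, $g_n(1)=u_n$.

\begin{theorem}\label{th:theta}
For every $\theta\in[0,1]$ there are positive constants $g^{(\theta)}$,
$c^{(\theta)}$ and $\gamma_\theta$ such that
$$
 g_n(\theta)\sim g^{(\theta)} n^{-7/2}\gamma_\theta^n,\qquad
 c_n(\theta)\sim c^{(\theta)} n^{-7/2}\gamma_\theta^n .
$$
\end{theorem}

\begin{corollary}\label{co:conn}
The probability that a random unlabelled planar graph is connected tends to
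$\bigl(\sum_{n\ge0}u_n\gamma_u^{-n}\bigr)^{-1}$. The probability that it has
at least $k$ isolated vertices tends to $\gamma_u^{-k}$.
\end{corollary}

We now take edges into account. Let $u_{n,m}$ and $c_{n,m}$ be the numbers
of unlabelled planar graphs, and of connected ones, with $n$ vertices and
$m$ edges. For $y>0$, let $\rho(y)$ be the radius of convergence of
$\sum c_{n,m}x^ny^m$ in $x$. We show that $\rho$ is analytic, and we put
$$
 \ell(s)=-\log\rho(e^s),\qquad \kappa(y)=\ell'(\log y),\qquad
 \lambda(y)=\ell''(\log y).
$$
It turns out that $\lambda>0$ and that $\kappa$ increases from $1$ to $3$.
Hence there is a unique $y_0$ with $\rho(y_0)=1$, and the number
$q_0=\kappa(y_0)$ lies in $(1,3)$.

\begin{theorem}\label{th:edges}
The number of edges of a random unlabelled planar graph on $n$ vertices is
asymptotically normal, with mean $\kappa(1)n+O(1)$ and variance
$\lambda(1)n+O(1)$. This also holds for connected graphs.
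\end{theorem}

\begin{theorem}\label{th:local}
There is a positive analytic function $c(y)$ with the following property.
Let $n\to\infty$ with $m/n$ in a compact subset of $(1,3)$, and define $y$
by $\kappa(y)=m/n$. Then
$$
 c_{n,m}\sim\frac{c(y)}{\sqrt{2\pi\lambda(y)}}\;n^{-4}\rho(y)^{-n}y^{-m}.
$$
If $m/n$ stays in a compact subset of $(q_0,3)$, then $u_{n,m}/c_{n,m}$ is
asymptotic to the convergent sum $\sum_{i,j}u_{i,j}\rho(y)^iy^j$.
\end{theorem}

For labelled graphs, an estimate of this form holds on the whole of $(1,3)$
with or without connectivity~\cite{GN}. For unlabelled graphs the
restriction to $(q_0,3)$ is necessary, as our last result shows.

\begin{theorem}\label{th:sparse}
The number $u_m^\circ$ of unlabelled planar graphs with $m$ edges and no
isolated vertices satisfies $u^\circ_m\sim u^\circ\cdot m^{-7/2}y_0^{-m}$,
with $u^\circ>0$. As $m\to\infty$, uniformly in~$n$,
$$
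 \frac{u_{n,m}}{u_m^\circ}=
 \Pr\left\{\mathcal N(0,1)\le\frac{q_0n-m}{\sqrt{\lambda(y_0)m/q_0}}\right\}
 +o(1).
$$
\end{theorem}

So if $m=\lfloor qn\rfloor$, then $u_{n,m}\sim u_m^\circ/2$ for $q=q_0$, and
$u_{n,m}\sim u_m^\circ$ for $0<q<q_0$. In the latter case a typical graph
has about $(1-q/q_0)n$ isolated vertices.

\medskip

As in~\cite{BGW,GN}, we decompose graphs into 2-connected and 3-connected
components, and we follow the singularity of the 3-connected series through
the resulting equations. The unlabelled form of these equations is due to
Walsh~\cite{Walsh} and to Gagarin, Labelle, Leroux and Walsh~\cite{GLLW};
see also~\cite{CFKS}. We recall it in Section~\ref{sec:pre}.

The difficulty is to show that the equations create no earlier singularity.
In~\cite{GN} this is checked on explicit formulas, which are not available
here. In Section~\ref{sec:B} we deduce it, for all edge weights at once,
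from the analogous property of planar maps. That property is classical; it
is the reason why a random map has a giant block~\cite{BFSS}. As
in~\cite{Stufler}, the non-trivial symmetries of 3-connected graphs only
have to be bounded, not enumerated. Sections~\ref{sec:est}
and~\ref{sec:laws} contain the asymptotic estimates and the limit laws.
Numerical calculations occur only in Section~\ref{sec:num}, where we
bound~$\gamma_u$.

\section{Preliminaries}\label{sec:pre}

Let $\mathbf p$ be a list of parameters and let $k$ be odd. We say that
$\Phi(z,\mathbf p)$ has \emph{type $k/2$ along $z=R(\mathbf p)$}, at a point
of this hypersurface with positive coordinates, if near that point
$$
 \Phi=P(z,\mathbf p)+Q(z,\mathbf p)X^k,\qquad X=\sqrt{1-z/R(\mathbf p)},
$$
where $P,Q,R$ are analytic and $Q$ does not vanish. Equivalently, $\Phi$ is
analytic in $(X,\mathbf p)$ and its first odd power of $X$ is $X^k$, with a
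non-vanishing coefficient. We use the transfer and quasi-powers theorems in
the following form \cite[Chapters VI and IX]{FS}.

\begin{prop}\label{pr:transfer}
Let $f(x,y)$ have non-negative coefficients. Assume that $f$ has type $5/2$
along $x=\rho(y)$ at $(\rho(y_*),y_*)$, and is analytic at all other points
with $|x|\le\rho(y_*)$, $|y|\le y_*$. Then, uniformly for complex $y$ near
$y_*$,
\begin{equation}\label{eq:transfer}
 [x^n]f(x,y)=c(y)\,n^{-7/2}\rho(y)^{-n}\bigl(1+O(1/n)\bigr),
\end{equation}
where $c$ is analytic and non-zero. If $y_*=1$ and
$\ell(s)=-\log\rho(e^s)$ satisfies $\ell''(0)>0$, then the parameter marked
by $y$ is asymptotically normal, with mean $\ell'(0)n+O(1)$ and variance
$\ell''(0)n+O(1)$.
\end{prop}

We turn to the generating functions. Consider a class of labelled graphs,
possibly with additional distinguished vertices that carry no label. Its
\emph{series} is
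$$
 \Phi(x,y,w)=\sum_\Gamma\ \sum_{\sigma\in\Aut(\Gamma)}
 \frac{x^{v-\mov(\sigma)}\,y^{e}\,w^{\mov(\sigma)}}{v!},
$$
where $v$ and $e$ are the numbers of labelled vertices and of edges of
$\Gamma$, and $\mov$ counts labelled vertices only. For $k\ge1$ we write
\begin{equation}\label{eq:k}
 \Phi_k=\Phi(w^k,y^k,w^k)=\sum\omega^k,\qquad \omega=w^vy^e,
\end{equation}
the sum being over isomorphism classes. For positive $y$ and $w$, the
quantity $\Phi_k^{1/k}$ is therefore non-increasing in $k$.

Let $G$ and $C$ be the series of planar graphs and of connected planar
graphs. Then $F=x\,\partial_xC$ is the series of rooted connected planar
graphs. To \emph{decorate} a graph is to attach a rooted connected planar
graph at each labelled vertex. By P\'olya's substitution rule, this amounts
to giving weight $z=F(x,y,w)$ to each fixed vertex and weight $F_k$ to each
vertex cycle of length $k\ge2$. The blocks and networks below are always
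counted with decorations, also in~(\ref{eq:k}). We regard their series as
power series in independent variables $z,y,w$, and a prime denotes the
derivative in~$z$.

A \emph{block} is a 2-connected planar graph or a single edge. Let
$B(z,y,w)$ be the series of blocks. Then $A=B'$ is the series of blocks with
an unlabelled root.

\begin{lemma}\label{le:BCG}
With $\Lambda=\sum_{k\ge2}A_k/k$, we have
\begin{gather}
 G=\exp\Bigl(C+\sum_{k\ge2}C_k/k\Bigr),\qquad
 F=x\exp\bigl(B'(F,y,w)+\Lambda\bigr),\label{eq:GF}\\
 C=F+B(F,y,w)-F\,B'(F,y,w).\label{eq:C}
\end{gather}
\end{lemma}

\begin{proof}
The first two equations are P\'olya's formula for sets, applied to the
components of a graph and to the blocks containing the root. For the third,
note that an automorphism of a connected graph fixes a non-empty subtree of
the vertex--block incidence tree. So its fixed vertices and fixed blocks
together outnumber its fixed incidences by one.
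\end{proof}

A \emph{network} is a connected graph with two unlabelled poles $0$ and
$\infty$ which is a single edge, or is 2-connected once the edge $0\infty$
is added. We call it \emph{planar} if it is planar with this edge.
Trakhtenbrot's theorem (see~\cite{Walsh,GLLW}) requires no planarity and
allows multiple edges. It says that a network other than the single edge is
of exactly one of three kinds: a series composition, which is the case when
it has a cut vertex; a parallel composition; or an \emph{$h$-network}. An
$h$-network arises in a unique way from a \emph{core}, that is, a
3-connected graph minus the edge $0\infty$, by substituting networks for the
edges.

Let $D$, $S$ and $H$ be the series of all planar networks, of the series
ones, and of the $h$-networks among them, for automorphisms that fix the
poles. Put
$$
 L=D-S,\qquad I=S+H.
$$
A bar means that we count instead the automorphisms that exchange the poles.
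Thus $\bar D_k$ is the part of the sum $D_k$ that comes from the decorated
networks isomorphic to their reversal.

Given an automorphism $\sigma$ of a graph $K$, let $\wt(K,\sigma)$ be the
product of the following factors. A fixed vertex gives $z$. An edge mapped
to itself gives $d$ if its ends are fixed and $\bar d$ if they are
exchanged. For $k\ge2$, a vertex cycle of length $k$ gives $F_k$, and an
edge cycle of length $k$ gives $D_k$ or $\bar D_k$, according to whether
$\sigma^k$ preserves or reverses its edges. Walsh's substitution
rule~\cite{Walsh,GLLW} states that the structures obtained by substituting
planar networks for the edges of $K$ have as their series the average of
$\wt(K,\sigma)$ over $\Aut(K)$, evaluated at $(d,\bar d)=(D,\bar D)$.
Summing over the isomorphism classes of 3-connected planar graphs, we define
$$
 T(z,d)=\sum_K\frac{z^{v(K)}d^{e(K)}}{|\Aut(K)|},\qquad
 E(z,d,\bar d,y,w)=\sum_K\sum_{\sigma\ne\mathrm{id}}
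 \frac{\wt(K,\sigma)}{|\Aut(K)|}.
$$
We also put $h(z,d)=2z^{-2}\partial_dT$. By Whitney's theorem, $2z^2d\,h$
counts rooted 3-connected planar maps by vertices and edges.

\begin{lemma}\label{le:net}
With $T$, $E$, $h$ and their partial derivatives evaluated at
$(d,\bar d)=(D,\bar D)$, we have
\begin{equation}\label{eq:sys}
\begin{aligned}
 S&=\frac{zD^2}{1+zD},& H&=h+\frac2{z^2}\,\partial_dE,&
 1+D&=(1+y)e^{I+\Pi},\\
 \bar S&=L_2(z+F_2\bar D),& \bar H&=\frac2{F_2}\,\partial_{\bar d}E,&
 1+\bar D&=(1+y)e^{\bar I+\bar\Pi}.
\end{aligned}
\end{equation}
Here $\Pi=\sum_{k\ge2}I_k/k$, and $\bar\Pi$ is the same sum with $\bar I_k$
in place of $I_k$ for odd $k$. Moreover,
\begin{equation}\label{eq:B}
\begin{split}
 B={}&T+E+\tfrac12\log(1+zD)-\tfrac12zD+\tfrac14z^2D^2
   +\tfrac12z^2\bigl(D-(1+D)I\bigr)\\
 &+\tfrac12F_2\bigl(\bar D-(1+\bar D)\bar I\bigr)
   +\tfrac14L_2(z+F_2\bar D)^2-\tfrac14D_2(z^2+F_2)+\Xi,
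\end{split}
\end{equation}
where $\Xi=-\sum_{k\ge2}\frac{\varphi(k)}{2k}\log(1-F_kL_k)$ and $\varphi$
is Euler's function, and
\begin{equation}\label{eq:B'}
 B'=\partial_zT+\partial_zE+\tfrac12zDS+z\bigl(D-(1+D)I\bigr)
   +\tfrac12F_2L_2(\bar D-zD_2).
\end{equation}
\end{lemma}

\begin{proof}
These are specializations of the equations in~\cite{GLLW}. Splitting a
series network after its first factor gives $S=zLD$, and splitting it at the
middle gives $\bar S=D_2(z+F_2\bar L)$. Hence $L=D/(1+zD)$ and
$L_2=D_2/(1+F_2D_2)$, and the first column of~(\ref{eq:sys}) follows. The
second column is the substitution rule. The third says that a network is a
set of series networks and $h$-networks in parallel, with an optional edge.

The dissymmetry theorem of~\cite[Section 3]{GLLW} expresses $B$ as the sum
of $T+E$, of
$$
 \frac{z^2}2\Bigl(D-(1+D)I+\frac{S^2-S_2}2\Bigr)+
 \frac{F_2}2\Bigl(\bar D-(1+\bar D)\bar I+\frac{\bar S^2-S_2}2\Bigr),
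$$
and of the series of polygons whose edges are replaced by non-series
networks. Averaging over the dihedral groups, this last series is
$$
 \frac12\log\frac1{1-zL}-\frac{zL}2-\frac{z^2L^2+F_2L_2}4+\Xi
 +\frac{F_2D_2}4\bigl(2z\bar L+F_2\bar L^2+z^2L_2\bigr).
$$
The relations for $S$ and $\bar S$ reduce the total to~(\ref{eq:B}).

Now write $I=\log\frac{1+D}{1+y}-\Pi$ and
$\bar I=\log\frac{1+\bar D}{1+y}-\bar\Pi$ in~(\ref{eq:B}). The partial
derivatives of the right-hand side in $D$ and $\bar D$ are
$\frac12z^2(S+H-I)=0$ and $\frac12F_2(\bar S+\bar H-\bar I)=0$. So $B'$ is
its partial derivative in $z$, which is~(\ref{eq:B'}).
\end{proof}

Finally we need some facts on maps. A \emph{plane network} is a rooted
non-separable planar map with at least two edges, with the root edge deleted
and its ends taken as poles. Let $N(z,\eta)$ be the ordinary generating
function of plane networks, without decorations, by non-pole vertices and
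edges. Define $r(d)$ for $d>0$ by
\begin{equation}\label{eq:t}
 d=\frac{3t^2}{(1-t)(1+3t)},\qquad r(d)=\frac{(1+3t)(1-t)^3}{16t^3},
 \qquad 0<t<1.
\end{equation}
The function $r$ is analytic with negative derivative, and
\begin{equation}\label{eq:eighth}
 r(d)\,d^2(1+d)=\frac{9t(1+2t)}{16(1+3t)^2}<\frac18 .
\end{equation}
The next lemma is derived in the appendix from the formulas of Brown and
Tutte~\cite{BT} and of Mullin and Schellenberg~\cite{MS}. Part (i) is well
known.

\begin{lemma}\label{le:maps}
Let $d>0$.

\emph{(i)} The series $T$ and $h$ have radius of convergence $r(d)$ in $z$,
and have types $5/2$ and $3/2$, respectively, along $z=r(d)$.

\emph{(ii)} If $0<z\le r(d)$, there is $\eta>0$ such that $N(z,\eta)=d$ and
$$
 \sum_M\bigl(2e(M)-1\bigr)z^{v(M)-1}\eta^{e(M)}<1,
$$
where $M$ runs over the rooted non-separable planar maps with at least two
vertices.
\end{lemma}

\section{Analysis of $B(z,y,w)$}\label{sec:B}

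Throughout this section $y>0$ and $0<w\le x$ are real numbers such that
$z=F(x,y,w)$ is finite. Unless we say otherwise, all series are evaluated at
this point. We often use the coefficientwise inequality
\begin{equation}\label{eq:deg2}
 B'\ \ge\ \tfrac12y^2\bigl(z^2D+F_2\bar D\bigr),
\end{equation}
whose right-hand side counts the blocks in which the root has degree two.

\begin{lemma}\label{le:dom}
We have $D<\infty$ and $z\le r(D)$. Moreover,
$\wt(K,\sigma)\le z^{v(K)}D^{e(K)}$ for all $K$ and $\sigma$, when
$(d,\bar d)=(D,\bar D)$.
\end{lemma}

\begin{proof}
By~(\ref{eq:GF}) $B'$ is finite, hence so is $D$ by~(\ref{eq:deg2}). Since
$h(z,D)\le D$, we get $z\le r(D)$. From $w\le x$ we obtain
$F_k\le F_1^k\le z^k$ and $\bar D_k\le D_k\le D_1^k\le D^k$.

It remains to show that $\bar D\le D$. Write $x=w+(x-w)$, and declare each
fixed vertex to be either ordinary, with weight $w$, or pinned, with weight
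$x-w$. Then $D$ and $\bar D$ count decorated networks with a set of pinned
vertices and an automorphism fixing each of them, and the weight no longer
depends on the automorphism. Those automorphisms that exchange the poles, if
there are any, form a coset of those that fix the poles.
\end{proof}

The following lemma is the key to the paper. It plays the role of Claims 1
and 2 in~\cite{GN}, which are verified there by computation.

\begin{lemma}\label{le:key}
We have $zB''<1$.
\end{lemma}

\begin{proof}
The series $B''$ counts blocks $\Gamma$ with two unlabelled poles, both
fixed. If $\Gamma+0\infty$ is planar, then $\Gamma$ is a non-series planar
network, and conversely. These blocks contribute $L=D/(1+zD)$.

Suppose that $\Gamma+0\infty$ is not planar, and apply Trakhtenbrot's
theorem to $\Gamma$. It is not a series composition, since it has no cut
vertex. It is not a parallel composition either. For in that case each
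factor, with the edge $0\infty$ added, would be a minor of $\Gamma$, and
planar graphs glued along an edge form a planar graph. So $\Gamma$ is an
$h$-network. Its core $K$ is planar and 2-connected. Since every edge of $K$
lies on a cycle, the substituted networks are planar networks, and therefore
$K+0\infty$ is not planar.

Let $\mathcal K$ be the set of isomorphism classes of cores $K$ such that
$K$ is a planar graph and $K+0\infty$ is not. The substitution rule and
Lemma~\ref{le:dom} give
\begin{equation}\label{eq:compare}
 zB''\le\frac{zD}{1+zD}+\sum_{K\in\mathcal K}z^{v(K)-1}D^{e(K)}.
\end{equation}

Take $\eta$ as in Lemma~\ref{le:maps}(ii), so that $N(z,\eta)=D$. The sum in
that lemma counts non-separable maps with an ordered pair of distinct
corners. We exhibit two disjoint families of such maps whose weights are the
two terms in~(\ref{eq:compare}). The vertices at the two corners serve as
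poles.

The first family consists of the non-series plane networks, marked at the
corners from which the root edge was deleted. Its weight is $zN/(1+zN)$.

For the second, fix for each $K\in\mathcal K$ an embedding, an orientation
of the edges, and a corner at each pole. Then substitute an arbitrary plane
network for each edge. The result is a non-separable map with two marked
corners. It determines $K$, by the uniqueness in Trakhtenbrot's theorem. It
also determines the network on each edge, because the embedded core is a
rooted map and so has no non-trivial automorphism. Hence this family has
weight $\sum_Kz^{v(K)-1}N^{e(K)}$. It is disjoint from the first one, since
joining the poles now produces a non-planar graph.

By Lemma~\ref{le:maps}(ii), the right-hand side of~(\ref{eq:compare}) is
less than~$1$.
\end{proof}

Since $B''\ge y$ and $D\ge y$, the last two lemmas and~(\ref{eq:eighth})
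imply
\begin{equation}\label{eq:small}
 x\max(y,y^3)\le z\max(y,y^3)<1 .
\end{equation}
Next we show that the terms produced by non-trivial symmetries are never
singular. A series \emph{converges beyond} a point with positive coordinates
if it converges at some point all of whose coordinates are strictly larger.

\begin{lemma}\label{le:tails}
The series $F_2$, $D_2$, $\Lambda$, $\Pi$, $\bar\Pi$ and $\Xi$ converge
beyond $(y,w)$. If $w\le1$, so does $\sum_{k\ge2}(C_k-w^k)/k$.
\end{lemma}

\begin{proof}
Let $\nu=w\max(y,y^3)$, which is less than 1 by~(\ref{eq:small}). In each of
the classes counted by $C,F,A,D$ we have $\sum\omega<\infty$. We also have
$v-1\le e\le3v+1$, so that $\omega=O(\nu^v)$. Multiply $y$ and $w$ by
$1+\varepsilon$. If $\varepsilon$ is small, the new weights satisfy
$$
 \tilde\omega^2\le(1+\varepsilon)^{8v+2}\omega^2=O(\omega),
$$
and so $\sum\tilde\omega^2<\infty$.

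In the classes counted by $A$ and $I$ we have $1\le v\le e\le3v$, hence
$\omega\le\nu^v$. For connected graphs, $\omega\le w\nu^{v-1}$. So in the
sums over $k$ that we have to consider, the $\tilde\omega$ are bounded by a
constant less than~1, and $\sum_{k\ge2}\sum\tilde\omega^k$ is finite.
Finally, $\Xi$ converges wherever $F_2$ and $D_2$ do, because
$F_kL_k\le(F_2L_2)^{k/2}$ and $F_2L_2=F_2D_2/(1+F_2D_2)<1$.
\end{proof}

A 3-connected planar graph $K$ can be drawn on the sphere so that all its
automorphisms are isometries~\cite{Mani}. If $\sigma\ne\mathrm{id}$ fixes
three vertices, or both ends of an edge, it is then the reflection in an
equator. The fixed vertices and the edges between them lie on the equator.
The other vertices are \emph{northern} or \emph{southern}. A
\emph{crossing edge}, one that joins the two hemispheres, joins a vertex to
its image. A \emph{spoke} is an edge from a northern vertex to a fixed one.
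Every fixed vertex meets a spoke, since its degree is at least three.

The next lemma is a weighted relative of the theorem of Bender and
Wormald~\cite{BW} that almost all polyhedra are asymmetric.

\begin{lemma}\label{le:E}
The series $E$ converges beyond $(z,D,\bar D,y,w)$.
\end{lemma}

\begin{proof}
Write $n=v(K)$ and $j=\mov(\sigma)$. As $F_2<F_1^2\le z^2$, there is $\nu<1$
with $F_2<(\nu z)^2$. The series $F_2$ and $D_2$ are continuous near $(y,w)$
by Lemma~\ref{le:tails}, and $F_k\le F_2^{k/2}$, $D_k\le D_2^{k/2}$. Hence,
for each $\varepsilon>0$, there is a strictly larger point at which
$$
 \wt(K,\sigma)\le(1+\varepsilon)^n\nu^j\,z^nD^{e(K)}
$$
for all $K$ and $\sigma$; on the right, $z$ and $D$ keep their original
values. Every $K$ underlies a rooted map, so
$\sum_Kz^nD^{e(K)}\le2z^2Dh<\infty$. For any $\delta>0$, the terms of $E$
with $j\ge\delta n$ therefore have a finite sum once $\varepsilon$ is small.
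It is now enough to show that, for some $\delta\in(0,1/4)$, the graphs on
$n$ vertices having an automorphism with $0<j<\delta n$ satisfy
$\sum z^nD^{e(K)}=O(2^{-n})$.

Such an automorphism is a reflection. Let $s$ be the number of spokes. Then
$s\ge n-j$. Also $s\le n$, because the spokes and their images form a
bipartite planar graph. So $K$ has $2n+O(j)$ edges off the equator.

Delete the crossing edges and shrink the closed southern hemisphere to a
point. Then merge parallel spokes as long as two of them bound a face of
degree two. We obtain a connected map with $j/2+1$ vertices and at most
$3j/2$ edges. There are $e^{O(j)}$ rooted maps of this size. We recover $K$
from the map and the following data:
\begin{enumerate}
\item the multiplicities of the merged spokes, which are at most $3j/2$
positive integers with sum $s\le n$;
\item the $s-(n-j)\le j$ pairs of cyclically consecutive spokes that share
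their fixed end;
\item the set of northern vertices that meet a crossing edge;
\item the set of pairs of consecutive fixed vertices that are adjacent.
\end{enumerate}
The last choice has total weight at most $(1+D)^n$. For given $n$ and $j$,
the sum of $z^nD^{e(K)}$ is thus at most
$$
 e^{O(j)}\Bigl(\sum_{i\le2j}\binom ni\Bigr)^2\bigl(zD^2(1+D)\bigr)^n,
$$
where the implied constant depends only on $D$. By~(\ref{eq:eighth}) the
last factor is less than $8^{-n}$, and the required bound follows for small
$\delta$.
\end{proof}

\section{Asymptotic estimates}\label{sec:est}

Fix $\theta\in(0,1]$ and $y_*>0$. Let $\rho(y)$ be the radius of convergence
of $F(x,y,\theta x)$, which is also that of $C(x,y,\theta x)$. It is
positive, since $u_n$ grows only exponentially. Put
$$
 \rho=\rho(y_*),\qquad w_*=\theta\rho,\qquad z_*=F(\rho,y_*,w_*).
$$
By~(\ref{eq:small}) and monotone convergence, $\rho$ and $z_*$ are finite.
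Hence all of Section~\ref{sec:B} applies at this \emph{base point}, where we
denote values by a star.

Our series are continuous at the real points below the base point, and
satisfy the equations of Section~\ref{sec:pre} there. By the uniqueness in
the implicit function theorem, the local solutions constructed below agree
with the series at those points, and so continue them analytically.

Write~(\ref{eq:sys}) as $(D,\bar D)=\Psi(z,D,\bar D,y,w)$. By
Lemmas~\ref{le:tails} and~\ref{le:E}, the only term of $\Psi$ that can be
singular at the base point is $h(z,D)$, and its first derivatives are finite
by Lemma~\ref{le:maps}. Let $J$ be the Jacobian matrix of $\Psi$ with
respect to $(D,\bar D)$ at the base point.

\begin{claim}\label{cl:J}
The matrix $J$ is non-negative and has spectral radius less than $1$.
\end{claim}

\begin{proof}
Inspection of~(\ref{eq:sys}) shows that $J\ge0$ and that both entries of
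$\partial_z\Psi$ are positive. The vector $\mathbf v=(D',\bar D')$ is finite
at the base point, by Lemma~\ref{le:key} and the derivative
of~(\ref{eq:deg2}). Differentiating the system and letting $z\uparrow z_*$
gives $\mathbf v=\partial_z\Psi+J\mathbf v$. So $\mathbf v>0$ and
$J\mathbf v<\mathbf v$ in both coordinates.
\end{proof}

\begin{claim}\label{cl:crit}
We have $z_*=r(D_*)$.
\end{claim}

\begin{proof}
Otherwise $z_*<r(D_*)$, and $T$ is analytic at $(z_*,D_*)$. By
Claim~\ref{cl:J} and the implicit function theorem, $D$ and $\bar D$ are
analytic at the base point, and by~(\ref{eq:B'}) so is $B'$. Since
$z_*B''<1$, the same theorem applied to~(\ref{eq:GF}) shows that
$F(x,y_*,\theta x)$ is analytic at $x=\rho$. This contradicts Pringsheim's
theorem.
\end{proof}

\begin{lemma}\label{le:singB}
At the base point, $B$ has type $5/2$ along some hypersurface $z=R(y,w)$.
\end{lemma}

\begin{proof}
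By Claim~\ref{cl:crit} and Lemma~\ref{le:maps}, we can write
$h=P(z,D)+Q(z,D)Z^3$ with $Z=\sqrt{1-z/r(D)}$. Replace $Z^3$ by a new
variable $\zeta$. The system becomes analytic, and its Jacobian matrix at
$\zeta=0$ is still $J$. So it has an analytic solution
$(D,\bar D)=(\Theta,\bar\Theta)(z,\zeta,y,w)$. At the base point,
$$
 \partial_z\Theta>0,\qquad
 \partial_\zeta\Theta=(1+D_*)\,Q\,\sum_{i\ge0}(J^i)_{11}\ne0 .
$$
The variable $Z$ is tied to the others by
$$
 Z^2=1-z/r\bigl(\Theta(z,Z^3,y,w)\bigr).
$$
The right-hand side has a negative derivative in $z$. Solving for $z$, we
get $1-z/R(y,w)=Z^2f(Z,y,w)$, with $R$ and $f$ analytic and positive at the
base point. Hence $Z$ is $X=\sqrt{1-z/R}$ times a non-vanishing analytic
function of $(X,y,w)$. In particular $D$ has type $3/2$.

By~(\ref{eq:B}), $B$ is analytic in $(X,y,w)$. By~(\ref{eq:B'}) and
Lemma~\ref{le:maps}, $B'$ is analytic in $(z,Z^3,y,w)$, so it has no term in
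$X^1$. Its coefficient of $X^3$ is non-zero at the base point,
because~(\ref{eq:deg2}) gives $B'''\ge\frac12y^2z^2D''\to\infty$ as
$z\uparrow z_*$.
\end{proof}

\begin{lemma}\label{le:singC}
The function $\rho(y)$ is analytic at $y_*$, and $C(x,y,\theta x)$ satisfies
the assumptions of Proposition~\ref{pr:transfer}.
\end{lemma}

\begin{proof}
As in~\cite{GN}, we invert at the singularity. By~(\ref{eq:GF}) we have
$x=\psi(F,y,w)$, where $\psi=z\exp(-B'-\Lambda)$. The function $\psi$ has
type $3/2$, and $\psi'>0$ at the base point by Lemma~\ref{le:key}. So, with
$\tau(y,w)=\psi(R(y,w),y,w)$,
$$
 1-\psi/\tau=X^2f(X,y,w),
$$
where now $f$ is analytic, with $f>0$ and $\partial_Xf\ne0$ at the base
point. It follows that $X=a_1\hat X+a_2\hat X^2+\cdots$ is analytic in
$(\hat X,y,w)$, where $\hat X=\sqrt{1-x/\tau}$ and $a_1a_2\ne0$. Therefore
$F=R(1-X^2)$ has type $3/2$ along $x=\tau(y,w)$. By~(\ref{eq:C}), $C$ is
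analytic in $(\hat X,y,w)$, and since $x\,\partial_xC=F$ it has type $5/2$.

For $w<w_*$ the series $F(\rho,y_*,w)$ converges, so $\tau(y_*,w)\ge\rho$.
Thus $\partial_w\tau\le0$ at the base point, and $x=\tau(y,\theta x)$ has a
simple root near $\rho$, analytic in $y$. The function $C(x,y,\theta x)$ has
type $5/2$ along this root.

Now let $(x,y)\ne(\rho,y_*)$ satisfy $|x|\le\rho$ and $|y|\le y_*$. The
monomials $x$, $x^2y$ and $x^3y^3$ occur in $F(x,y,\theta x)$, and so
$|F|<z_*$. Take $z_1\in(|F|,z_*)$ close to $z_*$. By Lemma~\ref{le:singB},
$B$ is analytic at $(z_1,y_*,w_*)$. Pringsheim's theorem, applied along the
ray through this point, shows that $B$ converges beyond it. Hence $B$ is
analytic at $(F,y,\theta x)$, and there
$$
 |FB''(F,y,\theta x)|\le z_*B''(z_*,y_*,w_*)<1.
$$
The implicit function theorem continues $F$, and with it $C$, to a
neighbourhood of $(x,y)$. By compactness, the root found above equals
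$\rho(y)$ for real $y$ near $y_*$.
\end{proof}

\medskip
\noindent\emph{Proof of Theorem~\ref{th:theta} and
Corollary~\ref{co:conn}.}
The case $\theta=0$ is proved in~\cite{GN}. For $\theta>0$ take $y_*=1$.
Then $\rho<1$ by~(\ref{eq:small}), and Lemma~\ref{le:tails} shows that
$\sum_{k\ge2}C_k/k$ converges beyond the base point. By~(\ref{eq:GF}) and
Lemma~\ref{le:singC}, Proposition~\ref{pr:transfer} applies to both $C$ and
$G$. This proves the theorem, with $\gamma_\theta=1/\rho$.

The coefficient of $(1-x/\rho)^{5/2}$ in $G$ is $G(\rho,1,\theta\rho)$ times
the one in $C$, which gives the first part of the corollary. For the second,
exactly $u_{n-k}$ unlabelled planar graphs on $n$ vertices have at least $k$
isolated vertices. \qed

\medskip

The case $\theta=1$ is the estimate in Theorem~\ref{th:main}.

\section{Gaussian limit laws}\label{sec:laws}

From now on $\theta=1$, and we write $C(x,y)$ and $G(x,y)$ for the ordinary
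generating functions $C(x,y,x)$ and $G(x,y,x)$.

\begin{claim}\label{cl:var}
We have $\lambda(y)>0$ for all $y>0$, and $\kappa$ maps $(0,\infty)$ onto
$(1,3)$.
\end{claim}

\begin{proof}
The function $\ell(s)=\lim\frac1n\log\sum_mc_{n,m}e^{sm}$ is convex. The
bounds $n-1\le m\le3n$ and~(\ref{eq:small}) give
$$
 \max(s,3s)\le\ell(s)\le\ell(0)+\max(s,3s).
$$
So $\ell'$ tends to $1$ at $-\infty$ and to $3$ at $+\infty$.

For the variance we use the classical ridge property of Laplace transforms.
By~(\ref{eq:transfer}) and the triangle inequality,
$\operatorname{Re}\ell(s+\zeta)\le\ell(s+\operatorname{Re}\zeta)$ for real
$s$ and small complex $\zeta$. Suppose that $\ell''(s)=0$. As $\ell$ is
analytic and not affine,
$$
 \ell(s+\zeta)=\ell(s)+\ell'(s)\zeta+a\zeta^k+O(\zeta^{k+1})
$$
with $k\ge3$ and $a$ real and non-zero. There is a non-real ray on which
$a\zeta^k>0$. On it $a\zeta^k>|a(\operatorname{Re}\zeta)^k|$, and the ridge
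inequality fails for small $\zeta$.
\end{proof}

\medskip
\noindent\emph{Proof of Theorems~\ref{th:edges} and~\ref{th:local}.}
Proposition~\ref{pr:transfer} applies to $C$ for every $y_*>0$. If
$y_*>y_0$ then $\rho(y_*)<1$, and as in the previous section it also applies
to $G$, with $c(y)$ replaced by $G(\rho(y),y)c(y)$. Taking $y_*=1$ gives
Theorem~\ref{th:edges}.

Let $\kappa(y)=m/n$. By Cauchy's formula,
$$
 c_{n,m}=\frac{y^{-m}}{2\pi}\int_{-\pi}^{\pi}
 [x^n]C(x,ye^{i\phi})\,e^{-im\phi}\,d\phi .
$$
Fix a small $\delta>0$. By Lemma~\ref{le:singC}, the integrand is
exponentially smaller than $\rho(y)^{-n}$ for $|\phi|\ge\delta$. For
$|\phi|<\delta$ it equals
$$
 c(ye^{i\phi})\,n^{-7/2}\rho(y)^{-n}
 \exp\bigl(-n\lambda(y)\phi^2/2+O(n|\phi|^3)\bigr)\bigl(1+O(1/n)\bigr).
$$
These estimates are locally uniform in $y$, and Laplace's method gives the
formula for $c_{n,m}$. The same computation applies to $G$ when $y>y_0$,
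that is, when $m/n>q_0$. \qed

\medskip
\noindent\emph{Proof of Theorem~\ref{th:sparse}.}
Graphs without isolated vertices are counted by
$$
 G^\circ(x,y)=\exp\Bigl(C(x,y)-x+\sum_{k\ge2}\frac{C(x^k,y^k)-x^k}{k}\Bigr).
$$
The sum over $k$ converges beyond $(1,y_0)$ by Lemma~\ref{le:tails}. Since
$\rho'(y_0)\ne0$, Lemma~\ref{le:singC} allows us to apply
Proposition~\ref{pr:transfer} to $G^\circ$ at $(1,y_0)$ with the roles of
$x$ and $y$ exchanged. This gives the estimate for $u_m^\circ$. It also
shows, on differentiating the inverse function of $\ell$, that the number
$V_m$ of vertices of a random such graph with $m$ edges is asymptotically
normal, with mean $m/q_0+O(1)$ and variance $\lambda(y_0)m/q_0^3+O(1)$.
Deleting the isolated vertices shows that
$u_{n,m}=u_m^\circ\Pr\{V_m\le n\}$, and the theorem follows. \qed

\section{The growth constant}\label{sec:num}

It remains to prove the bounds in Theorem~\ref{th:main}. All series are now
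evaluated at the base point for $y=\theta=1$, so that $x=w=\rho=1/\gamma_u$.
By Claim~\ref{cl:crit}, $D$ and $z=r(D)$ are given by~(\ref{eq:t}) for some
$t$. The appendix lists $S$, $h$ and $z\,\partial_zh$ as functions of $t$.
We put $\varepsilon=H-h$.

Let $\hat\gamma(y)$ be the growth constant of \emph{labelled} planar graphs
with weight $y$ per edge. In~\cite{GN} it is shown that our values of $z$
and $D$ are the singular ones for labelled graphs with edge weight
$\hat y=Y(t)$, where $1+Y(t)=(1+D)e^{-S-h}$, and that
$\hat\gamma(\hat y)=z^{-1}\exp B'(z,\hat y,0)$. On the other hand,
$\gamma_u=z^{-1}\exp(B'+\Lambda)$. Using~(\ref{eq:sys}), and
using~(\ref{eq:B'}) for both values of $B'$, we obtain
\begin{gather}
 \hat y=2e^{\Pi+\varepsilon}-1,\notag\\
 \log\frac{\gamma_u}{\hat\gamma(\hat y)}=\Lambda
 +\tfrac12F_2L_2(\bar D-zD_2)+\partial_zE-z(1+D)\varepsilon.
 \label{eq:gamma}
\end{gather}
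The function $\log\hat\gamma(e^s)$ is convex, and its slope at $0$ is
$2.2132\ldots$ by \cite[Theorem~2]{GN}. At $t=0.628$, the formulas in the
appendix give $Y>1.0085$ and $\hat\gamma(Y)<27.744$. Hence
\begin{equation}\label{eq:chord}
 2.213\log y\le\log(\hat\gamma(y)/\gamma)\le2.23\log y
 \qquad\text{for } 1\le y\le1.0085 .
\end{equation}

\begin{claim}\label{cl:apriori}
We have $0.0376<z<0.0382$, $1.094<D<1.101$, and
\begin{gather*}
 1.075<\bar D\le D,\qquad 1\le L_2\le D_2<1.004,\qquad
 0\le\partial_zE<0.00018,\\
 \varepsilon\le h<0.00213,\qquad z\,\partial_zh-2h<0.0055 .
\end{gather*}
Moreover, $\rho^k\le\Phi_k\le\rho^k(1.05-\rho)$ for $\Phi\in\{F,A,I\}$ and
$k\ge2$.
\end{claim}

\begin{proof}
Each of the classes counted by $F,A,I$ has one member of weight $\rho$, and
all other members have weight at most $\rho^2$. So the last assertion holds
for $\Phi$ as soon as $\Phi\le0.05$.

We know that $\rho\le1/\gamma<0.0368$. Since $B(z,1,0)$ is finite, $z$ is at
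most the labelled singular value, and so $t>0.62637$. A 3-connected planar
graph has at most one non-trivial automorphism fixing both ends of a given
edge, hence $\varepsilon\le h$ by Lemma~\ref{le:dom}. Therefore
$$
 I\le S+2h=\frac{t^2(1-t)(3+5t)}{(1+2t)(1+3t)^2}<0.0482,
$$
this function being decreasing for $t\ge0.6$. It follows that $\Pi<0.0008$,
so $1+D<2e^{0.049}$ and $t<0.6276$. The bounds on $z$, $D$, $h$ and
$z\,\partial_zh-2h$ hold throughout $0.62637<t<0.6276$.

Choosing a neighbour of the root as a second pole shows that
$A\le zD<0.05$. Next, $D_2\le1+\rho(D-1)$, and $\bar S\ge z$ gives
$\bar D\ge1+2z$. Finally, each vertex-rooted 3-connected planar graph
underlies a rooted map, so $z\,\partial_zE\le2z^2Dh$ by Lemma~\ref{le:dom}.
\end{proof}

The quantity $\varepsilon$ is half the sum of $\wt(K,\sigma)/(z^2D)$ over
the 3-connected planar graphs $K$ with a directed root edge and a reflection
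$\sigma$ fixing both its ends. Write
$\varepsilon=\varepsilon_1+\varepsilon_2$, where $\varepsilon_1$ collects
the terms with exactly one northern vertex.

\begin{claim}\label{cl:eps}
We have $0.65F_2<\varepsilon_1<0.67F_2D_2^2$. Let $\alpha=D_2/D^2$ and
$\beta=F_2/z$. If $\alpha+\beta\le7/8$, then
$$
 \varepsilon_2\le1.8\,\alpha^2\beta^2z^{-1}(z\,\partial_zh-2h).
$$
\end{claim}

\begin{proof}
If there is one northern vertex, each fixed vertex is adjacent to it and to
its image. By 3-connectivity the fixed vertices induce a cycle or a path.
There is no crossing edge in the case of a cycle. In the case of a path it
is optional, except that it is required when the path is a single edge. With
$p=zDD_2$, this gives
$$
 \varepsilon_1=\frac{F_2D_2^2}2
 \Bigl(\frac{Dp}{1-p}+\frac{1+\bar D}{(1-p)^2}-1\Bigr).
$$
By Claim~\ref{cl:apriori}, the bracket lies between $1.3$ and $1.34$.

In general, take the south to lie on the left of the root edge. Replace the
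southern vertices by a single vertex $o$, joined to all fixed vertices and
to the northern ends of the crossing edges. The resulting rooted map $M$ is
3-connected. Indeed, for any other vertex $a$, the graph $M-\{o,a\}$ is a
quotient of the connected graph $K-\{a,\sigma a\}$. And if two vertices
other than $o$ separated $M$, a component not containing $o$ would consist
of northern vertices without crossing edges, so the same two vertices would
separate $K$.

The vertex $o$ is the third vertex of the face to the left of the root edge.
So $(K,\sigma)$ is determined by $M$ and the set of northern vertices.
Suppose that $M$ has $k+3$ vertices, $i$ of them northern. Each of the
$k-i+2$ fixed vertices meets a spoke, which has weight $D_2$, and a new edge
to $o$, which has no weight in $K$. All other edges have weight at most $D$.
Hence
$$
 \wt(K,\sigma)\le z^{-1}\alpha^{k-i+2}\beta^i\cdot z^{v(M)}D^{e(M)}.
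$$
Now
$$
 \sum_{i\ge2}\binom ki\alpha^{k-i}\beta^i\le
 \binom k2\beta^2(7/8)^{k-2}\le1.8\,(k-1)\beta^2,
$$
and summing over $M$ gives the bound on $\varepsilon_2$.
\end{proof}

\medskip
\noindent\emph{End of the proof of Theorem~\ref{th:main}.}
Suppose that $\rho\le1/27.5$. Claim~\ref{cl:apriori} gives $F_2<0.001341$
and $\Lambda,\Pi<0.00069$, as well as $\alpha<0.839$ and $\beta<0.0357$. By
Claim~\ref{cl:eps}, $\varepsilon_1<0.00091$ and $\varepsilon_2<0.00024$. So
$\log\hat y\le2(\Pi+\varepsilon)<0.00368$, and (\ref{eq:gamma})
and~(\ref{eq:chord}) yield
$$
 \log(\gamma_u/\gamma)<0.00821+0.00069+0.00075+0.00018=0.00983 .
$$
This is a contradiction, as $\log(27.5/\gamma)>0.0099$. Hence
$\gamma_u<27.5$.

Now that $\rho>1/27.5$, we have $F_2>0.001322$, $\Lambda,\Pi>0.000677$ and
$\varepsilon>0.000859$. Thus $\log\hat y>0.00306$ and, since $\hat\gamma$ is
increasing,
$$
 \log(\gamma_u/\gamma)>0.00677+0.00067+0.00068-0.00018=0.00794 .
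$$
This gives $\gamma_u>27.44$. \qed

\section{Concluding remarks}

In contrast with the labelled case, we have no closed form for the
constants, because they involve the series $E$ and the values of the
generating functions at $\rho^2,\rho^3,\dots$. Keeping the leading terms
in~(\ref{eq:gamma}) suggests that $\gamma_u\approx27.455$, but we have
proved only the bounds in Theorem~\ref{th:main}.

Theorems~\ref{th:local} and~\ref{th:sparse} cover every fixed edge density
in $(0,3)$. They give no asymptotic formula for $u_{n,m}$ when $m=3n-o(n)$,
or when $\sqrt n\ll m-q_0n\ll n$. It would also be natural to extend
Theorem~\ref{th:main} to the graphs embeddable in a fixed surface.

\section*{Appendix}

\noindent\emph{Proof of Lemma~\ref{le:maps}.}
Brown and Tutte~\cite{BT} proved that $z\eta N=ab(1-a-b)$, where $a$ and $b$
are the power series defined by
$$
 z\eta=a(1-b)^2,\qquad \eta=b(1-a)^2 .
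$$
Put $d=N$, $U=a/(1-a-b)$ and $V=b/(1-a-b)$. Then
$$
 U=zd(1+V)^2,\qquad V=d(1+U)^2,\qquad \eta=\frac{V(1+V)^2}{(1+U+V)^3}.
$$
Trakhtenbrot's decomposition of plane networks gives
$$
 2h(z,d)=\frac d{1+d}-\frac{zd^2}{1+zd}-\eta,
$$
which is the formula of Mullin and Schellenberg~\cite{MS}; compare
\cite[Section 2]{GN}.

(i) Fix $d>0$, use $U$ as a parameter, and let $\Delta=1+U+V-3UV$. Then
$$
 \frac{\partial\log z}{\partial U}=\frac{\Delta}{U(1+U)(1+V)},\qquad
 \frac{\partial\log\eta}{\partial U}=\frac{-\Delta}{(1+U)(1+V)(1+U+V)},
$$
and so $z\,\partial_z\eta=-a\eta$. The equation $U=zd(1+d(1+U)^2)^2$ is of
Lagrange form. Hence $U$ converges up to the point where $\Delta=0$, and has
type $1/2$ there \cite[Section VI.7]{FS}. This point is
$$
 U=\frac1{3t},\qquad V=\frac{1+3t}{3(1-t)},\qquad z=r(d).
$$
At it $\partial\eta/\partial U=0$, while
$\partial a/\partial U=\frac12(1+V)/(1+U+V)^2\ne0$. So $\partial_z\eta$ has
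type $1/2$, and $\eta$ and $h$ have type $3/2$. They have no smaller
positive singularity. Since $r'\ne0$, integrating in $d$ gives the assertion
on $T$.

(ii) For $0<z\le r(d)$, the values of $U$ and $V$ define positive numbers
$a,b,\eta$ that satisfy the equations above. The inequality $\Delta\ge0$
reads $4ab\le(1-a)(1-b)$. We must check that these values of $a$ and $b$ are
the sums of the Brown--Tutte series, that is, that they form the least
non-negative solution of $a=z\eta(1-b)^{-2}$, $b=\eta(1-a)^{-2}$. The map
$$
 s\mapsto z\eta\bigl(1-\eta(1-s)^{-2}\bigr)^{-2}
$$
is strictly convex on $[0,a]$, and it fixes $a$ with derivative
$4ab/((1-a)(1-b))\le1$. So it has no smaller fixed point, and
$N(z,\eta)=d$.

Implicit differentiation at fixed $z$ gives the power series identity
$\eta\,\partial_\eta(z\eta N)=ab(2-a-b)$. Including the single edge, the sum
in the lemma is therefore
$$
 z\eta+2ab(2-a-b)-ab(1-a-b)=1-(1-a)(1-b)-\eta<1 . \qed
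$$

\medskip

On the curve $z=r(d)$ we have $a=(1-t)/(1+3t)$ and $b=t$. The functions used
in Section~\ref{sec:num} are
\begin{gather*}
 S=\frac{9t^2(1-t)}{(3+t)(1+3t)^2},\qquad
 h=\frac{5t^4(1-t)}{2(1+2t)(3+t)(1+3t)^2},\\
 z\,\partial_zh=\frac{8t^4(1-t)(6+t)}{(3+t)^2(1+3t)^3},\qquad
 Y=\frac{(1+2t)\,e^{-S-h}}{(1-t)(1+3t)}-1 .
\end{gather*}
According to the appendix of~\cite{GN}, $Y=1$ at $t=0.6263716\ldots$, and
$$
 \hat\gamma(Y)=\frac{16t^3e^{-W}}{(1-t)^3\sqrt{1+3t}},
$$
where
\begin{align*}
 W={}&\frac{(3t-1)(1+t)^3\log(1+t)}{16t^3}
   +\frac{(1+3t)(1-t)^3\log(1+2t)}{32t^3}\\
  &+\frac{(1-t)(185t^4+698t^3-217t^2-160t+6)}{64t(1+3t)^2(3+t)}.
\end{align*}
At $t=0.628$ these give $Y\approx1.00851$, $W\approx0.490956$ and
$\hat\gamma(Y)\approx27.7430$.

\begin{thebibliography}{99}

\bibitem{BFSS} C. Banderier, P. Flajolet, G. Schaeffer and M. Soria,
\emph{Random maps, coalescing saddles, singularity analysis, and Airy
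phenomena}, Random Structures Algorithms \textbf{19} (2001), 194--246.

\bibitem{BGW} E. A. Bender, Z. Gao and N. C. Wormald, \emph{The number of
labeled 2-connected planar graphs}, Electron. J. Combin. \textbf{9} (2002),
R43.

\bibitem{BW} E. A. Bender and N. C. Wormald, \emph{Almost all convex
polyhedra are asymmetric}, Canad. J. Math. \textbf{37} (1985), 854--871.

\bibitem{BFKV} M. Bodirsky, \'E. Fusy, M. Kang and S. Vigerske,
\emph{Enumeration and asymptotic properties of unlabeled outerplanar
graphs}, Electron. J. Combin. \textbf{14} (2007), R66.

\bibitem{BGHPS} N. Bonichon, C. Gavoille, N. Hanusse, D. Poulalhon and
G. Schaeffer, \emph{Planar graphs, via well-orderly maps and trees}, Graphs
Combin. \textbf{22} (2006), 185--202.

\bibitem{BT} W. G. Brown and W. T. Tutte, \emph{On the enumeration of rooted
non-separable planar maps}, Canad. J. Math. \textbf{16} (1964), 572--577.

\bibitem{CFKS} G. Chapuy, \'E. Fusy, M. Kang and B. Shoilekova, \emph{A
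complete grammar for decomposing a family of graphs into 3-connected
components}, Electron. J. Combin. \textbf{15} (2008), R148.

\bibitem{DVW} A. Denise, M. Vasconcellos and D. J. A. Welsh, \emph{The
random planar graph}, Congr. Numer. \textbf{113} (1996), 61--79.

\bibitem{DFKKR} M. Drmota, \'E. Fusy, M. Kang, V. Kraus and J. Ru\'e,
\emph{Asymptotic study of subcritical graph classes}, SIAM J. Discrete Math.
\textbf{25} (2011), 1615--1651.

\bibitem{FS} P. Flajolet and R. Sedgewick, \emph{Analytic Combinatorics},
Cambridge University Press, 2009.

\bibitem{GLLW} A. Gagarin, G. Labelle, P. Leroux and T. Walsh,
\emph{Two-connected graphs with prescribed three-connected components},
arXiv:0712.1869; published in Adv. in Appl. Math. \textbf{43} (2009),
46--74.

\bibitem{GN} O. Gim\'enez and M. Noy, \emph{Asymptotic enumeration and limit
laws of planar graphs}, J. Amer. Math. Soc. \textbf{22} (2009), 309--329;
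arXiv:math/0501269.

\bibitem{LW} V. A. Liskovets and T. R. Walsh, \emph{Ten steps to counting
planar graphs}, Congr. Numer. \textbf{60} (1987), 269--277.

\bibitem{Mani} P. Mani, \emph{Automorphismen von polyedrischen Graphen},
Math. Ann. \textbf{192} (1971), 279--303.

\bibitem{MSW} C. McDiarmid, A. Steger and D. J. A. Welsh, \emph{Random
planar graphs}, J. Combin. Theory Ser. B \textbf{93} (2005), 187--205.

\bibitem{MS} R. C. Mullin and P. J. Schellenberg, \emph{The enumeration of
$c$-nets via quadrangulations}, J. Combin. Theory \textbf{4} (1968),
259--276.

\bibitem{Stufler} B. Stufler, \emph{Asymptotic enumeration of unlabelled
cubic planar graphs}, arXiv:2606.17992 (2026).

\bibitem{Walsh} T. R. S. Walsh, \emph{Counting unlabelled three-connected
and homeomorphically irreducible two-connected graphs}, J. Combin. Theory
Ser. B \textbf{32} (1982), 12--32.

\end{thebibliography}

\end{document}
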